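# The Lifshitz law for the three-dimensional Ising model at zero temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that under zero-temperature Glauber dynamics on $\mathbb Z^3$, a cube of minus spins of side $L$ disappears in a time of order exactly $L^2$. We prove the lower bound in every dimension. We also prove a lower bound of order $L^2$ on the mixing time with plus boundary conditions at every sufficiently low fixed temperature.

## 1. Introduction

Let $Q=\{1,\dots,L\}^d$, $d\ge2$. In zero-temperature Glauber dynamics each spin, at rate 1, adopts the majority value of its $2d$ neighbours, and ties are broken by a fair coin. Start with minus on $Q$ and plus elsewhere. The spins outside $Q$ never change. Let $\tau_L$ be the time at which the last minus disappears.

At inverse temperature $\beta$, let $T_{\rm mix}$ be the total variation mixing time, with threshold $1/4$, of the rate-1 heat-bath dynamics in $Q$ with plus boundary conditions.

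Interfaces are expected to move by mean curvature. This leads to the *Lifshitz law* [Li]: $\tau_L$, and $T_{\rm mix}$ at low temperature, should be of order $L^2$.

### Previous results

- For $d=2$, $\tau_L$ is of order $L^2$ [FSS, CMST], and the scaling limit of the droplet is known [LST].
- For $d=3$, Caputo, Martinelli, Simenhaus and Toninelli [CMST] proved that $cL^2/\log L\le\tau_L\le L^2(\log L)^C$ with high probability. They asked how to remove both logarithmic corrections.
- For $d\ge4$, Lacoin [La] proved $\tau_L=O(L^2(\log L)^{10})$. He noted that the best lower bound was the trivial $cL$ and asked for any improvement.
- At fixed low temperature, Bodineau and Martinelli [BM] proved, up to logarithms, lower bounds $L$ on the relaxation time in $d=2$ and $L^2$ on the logarithmic Sobolev constant. I know of no earlier lower bound on $T_{\rm mix}$ with exponent larger than 1.

In related recent work, Ganguly and Gheissari [GG] prove a polynomial upper bound on $T_{\rm mix}$ in $d=2$, and Aggarwal and Toninelli [AT] study the mixing time of lozenge tilings of the hexagon.

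### New results

Constants $c,C>0$ depend only on $d$ and may change from line to line.

**Theorem 1.** For every $d\ge2$ and all large $L$, $\ \mathbb P(\tau_L<cL^2)\le\exp(-L^c)$.

**Theorem 2.** For $d=3$ and all large $L$, $\ \mathbb P(\tau_L>CL^2)\le\exp(-L^c)$.

**Theorem 3.** For every $d\ge2$ there is $\beta_0$ such that, for each fixed $\beta\ge\beta_0$ and all large $L$, $\ T_{\rm mix}\ge cL^2/\beta$.

Theorems 1 and 2 establish the zero-temperature Lifshitz law in three dimensions. By [CMST, Lemma 1] they also give $T_{\rm mix}\asymp L^2$ for $d=3$ and $\beta\ge C\log L$, which answers the question in [CMST]. Together with [La], Theorem 1 gives $\tau_L=L^{2+o(1)}$ in every dimension. We do not remove the logarithms from the upper bound for $d\ge4$, and we prove no upper bound at fixed temperature.

### Method

We take the voting viewpoint of Section 2 and the antisymmetry behind (5.3) from Huang and Durrett [HD], who build on Etheridge, Freeman and Penington [EFP]. There, a spin is computed by voting along its backward genealogy. The vote is monotone and odd, so a flat front does not move. A curved front is then controlled by comparing it, over short times, with a slowly displaced flat one.

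In [HD] a small parameter makes the genealogy a tree, so the votes can be analysed by iterating one function. The Ising dynamics is also a majority vote, but it has no small parameter. Our proofs rest on estimates based on reversibility.

For Theorem 1, we move the flat faces of the cube inwards at speed $K/L$ and show that erosion from the corners cannot overtake them.

For Theorem 2, we sweep the cube with a front that is curved in only one direction. An identity of Wilson [W] for the tower moves of [LRS] shows that the average height of this front relaxes diffusively towards the flat front. Translation invariance and positive association turn this into a pointwise bound. As in [CMST], we then peel off successive layers.

## 2. Voting and standard tools

Give each site a rate-1 Poisson clock. At each ring, discard one uniformly chosen neighbour and adopt the majority of the other $2d-1$. This is exactly the zero-temperature dynamics. We call the rings and discarded neighbours the *ballots*.

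Processes with the same ballots preserve order. The spin at $(x,t)$ depends only on its genealogy, meaning the nearest-neighbour chains of rings that lead backwards in time from $(x,t)$.

A measure is *associated* if any two decreasing functions have nonnegative covariance. We use the following facts.

**(F1)** [FKG] The uniform measure on a finite distributive lattice is associated.

**(F2)** [Ho] Let $\Omega,\Omega'$ be finite nonempty sets of integer arrays. If $h\vee h'\in\Omega$ and $h\wedge h'\in\Omega'$ for all $h\in\Omega$ and $h'\in\Omega'$, then the uniform measure on $\Omega$ stochastically dominates the one on $\Omega'$.

**(F3)** [Ha] A monotone continuous-time chain on a finite partially ordered set preserves association if it jumps only between comparable states.

**(F4)** Suppose that from every state of a set $S$, a chain stays in $S$ for time $\delta\le1$ with probability at least $1/e$. By the strong Markov property,
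$$\mathbb P(X\text{ visits }S\text{ during }[t_1,t_2])\le \frac e\delta\int_{t_1}^{t_2+1}\mathbb P(X_t\in S)\,dt .$$

**(F5)** [Ly] Let $\Pi$ be the orthogonal projection onto the span of $N$ linearly independent functions $\chi_p$ on a finite set. Choose $\{z_1,\dots,z_N\}$ with probability proportional to $|\det\chi_p(z_k)|^2$. A set $S$ is then fully occupied with probability $\det\Pi|_S\le\prod_{z\in S}\Pi(z,z)$. For real $\varphi$,
$$\operatorname{Var}\sum_k\varphi(z_k)=\|(1-\Pi)\varphi\Pi\|_{HS}^2 .$$

## 3. Proof of Theorem 1

Put $m=\lfloor L/4\rfloor$, $v=K/m$ and $r(t)=\lfloor vt\rfloor$, where $K$ is a large constant. We consider times $t<m/v=m^2/K$.

Modify the dynamics by setting all spins outside $\{r(t)+1,\dots,L-r(t)\}^d$ to plus. This only shortens the life of the droplet. The shrinking cube always has side at least $L/2$.

Define a *corner process* $\lambda_t$, started empty, whose states are the down-sets of the box $\{r(t)+1,\dots,r(t)+m\}^d$. Each site tries to join and to leave, each at rate $1/2$. An attempt succeeds if the result is a down-set of the box. When $r(t)$ increases, $\lambda_t$ is intersected with the new box.

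As long as the plus region at each corner of the shrinking cube has extent at most $m/2$ in every direction, these $2^d$ regions evolve as corner processes and no other spin flips. By symmetry, it suffices to show that, outside an event of probability $\exp(-L^c)$,
$$x_1-r(t)\le m/2\qquad\text{for all }t<m/v\text{ and }x\in\lambda_t. \tag{3.1}$$

Choose $J$ with $m<2^J\le2m$, and set
$$a_j=2^{J-j},\qquad b_j=\lceil m2^{-j/4}/20\rceil,\qquad n_j=1+\sum_{i<j}b_i .$$
Then $n_J\le m/2$ for large $L$. Let $G_j$ be the event that at no time $t<m/v$ is there an $x\in\lambda_t$ with
$$x_1-r(t)\ge n_j\quad\text{and}\quad\prod_{i\ge2}(x_i-r(t))\ge a_j^{d-1}.$$
The event $G_0$ is certain, and $G_J$ implies (3.1). We bound $\mathbb P(G_j\setminus G_{j+1})$.

**Comparison with a symmetric chain.** Fix an integer $0\le r<m$ and put $s=(r-a_j)_+/v$. Use the coordinates $y_1=x_1-r-n_j+1$ and $y_i=x_i-r$ for $i\ge2$.

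On $G_j$, the part of $\lambda_t$ in the orthant $\{y_i\ge1\text{ for all }i\}$ is empty at time $s$. During $[s,(r+1)/v)$ it lies in
$$P_j=\Big\{y\in\{1,\dots,m\}^d:\ \prod_{i\ge2}y_i<a_j^{d-1}\Big\}.$$
It is therefore contained in $\eta_{t-s}$, where $\eta$ is the down-set process in $P_j$ that starts empty and uses the same attempts. Indeed, a site that joins the smaller set also joins or already belongs to the larger one. A site that leaves the larger set also leaves or is already absent from the smaller one.

If $G_{j+1}$ fails while $r(t)=r$, then $|\eta|$ reaches $V_j=b_ja_{j+1}^{d-1}$ within time $2a_j/v$.

**Counting.** The number of lines in direction 1 that meet $P_j$ is at most the volume of $\{y\in[0,a_0]^{d-1}:\prod y_i\le a_j^{d-1}\}$. This volume is at most $C(j+1)^{d-2}a_j^{d-1}$. Each line contributes at most 1 to the jump rate of $\eta$.

In a plane parallel to directions 1 and 2 that contains $q$ of these lines, the number of down-sets is
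$$\binom{q+m}{q}\le z^{-q}e^{2zm}\qquad(0<z\le1/2).$$
Take $z=\frac12(a_j/a_0)^{d-1}$ and multiply over the $m^{d-2}$ planes. It follows that both the total jump rate and the logarithm of the number of states are at most
$$B_j=C(j+1)^da_j^{d-1}.$$

**Displacement.** We use Davies' method [D]. The generator $\mathcal L$ of $\eta$ is symmetric. For $0\le\gamma\le1$, the symmetric part of $e^{\gamma|\cdot|}\mathcal Le^{-\gamma|\cdot|}$ is at most $B_j(\cosh\gamma-1)\le B_j\gamma^2$. Hence
$$\mathbb P(\eta_t=\xi)\le\exp(-\gamma|\xi|+tB_j\gamma^2).$$
Take $\gamma=\sqrt{v/a_j}$. For $t\le3a_j/v$ we obtain
$$\mathbb P(|\eta_t|\ge V_j)\le\exp(4B_j-\gamma V_j).$$
Since $\gamma V_j\ge c\sqrt K\,2^{j/4}a_j^{d-1}$, we can choose $K$, independently of $j$, so that the exponent is at most $-2^{j/4}a_j^{d-1}\le-m^{1/4}$.

Apply (F4) with $\delta=1/B_j$ and sum over $r$ and $j$. This costs only a power of $L$, so (3.1) follows. ∎

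## 4. Periodic stacks of paths

In Sections 4–6, $d=3$. A *stack* is an integer array $h_k(x)$, with $k\in\mathbb Z$ and $x$ in an interval of integers, such that
$$h_k(x)\equiv x \pmod 2,\qquad |h_k(x+1)-h_k(x)|=1,\qquad h_k\le h_{k+1}.$$
The sequence $(h_k(x))_k$ is the *fibre* at $x$.

Give the site $(i,j,k)$ the coordinates $x=i-j$ and $y=i+j-1$, and declare it plus when $y<h_k(x)$. In such a configuration every site automatically agrees with three of its neighbours. The voting dynamics thus becomes the *stack dynamics*: each $h_k(x)$ tries to change by $+2$ and by $-2$, each at rate $1/2$, and an attempt succeeds if the result is a stack.

We work on $|x|\le\ell$, with frozen end fibres and the periodicity condition $h_{k+N}=h_k+2N$. Common attempts preserve order, including when the end fibres are ordered rather than equal. This remains true if the processes are restricted by a common floor and ceiling.

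For large $\ell$, set
$$H=\ell^{1/10},\qquad a=H/100,\qquad R=4H.$$
Choose an odd integer $\rho$ within 2 of $\ell H^{-3/2}$, and an odd multiple $N$ of $\rho$ in $[\ell^5,2\ell^5]$. Put
$$\Theta=H^2N/\ell .$$

**Proposition 4.** There is an absolute constant $K$ such that the following holds for large $\ell$. Let $|s|\le1/2$, and let $h^0_k(x)=2k+p(x)$ be a stack with
$$|p(x)-p(0)-sx-Hx^2/\ell^2|\le2\qquad(|x|\le\ell).$$
With probability at least $1-\exp(-cH^{1/4})$, the periodic dynamics started from $h^0$ satisfies $h_0(0)\ge p(0)+H/2$ at all times in $[K\ell^2,\ell^4]$.

We first normalise. Change $s$ by at most $2/N$, keeping $|s|\le1/2$, so that $m_*=N(1+s)/2$ is an integer. Write
$$u_k(x)=h_k(x)-2k-sx,\qquad \bar u(x)=\frac1N\sum_{k=1}^Nu_k(x).$$
After adding an even constant to $p$, the initial state satisfies
$$\big|u^0_k(x)-2a+H(1-x^2/\ell^2)\big|\le4. \tag{4.1}$$

### An equilibrium measure

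Put $M=2N$ and $z_k(x)=(h_k(x)+x)/2+k$. The stack conditions become
$$z_k<z_{k+1},\qquad z_{k+N}=z_k+M,\qquad z_k(x+1)-z_k(x)\in\{0,1\}.$$
The function
$$V(z)=\prod_{1\le i<j\le N}2\sin\frac{\pi(z_j-z_i)}M$$
is positive on admissible fibres.

Let $\nu$ be the probability measure on periodic stacks with $\bar u(\pm\ell)=0$ whose weights are $V(z(-\ell))V(z(\ell))$. Given the end fibres it is uniform, so it is stationary for the dynamics.

A *block* of a fibre is a maximal set of indices with equal $h_k(x)$. Let $B_x$ be the sum of $n^4$ over the blocks of length $n\le R+1$ in one period.

**Lemma 5.**

(a) We have $\nu(\max_x|\bar u(x)|\ge1)\le e^{-cN/\ell}$. There is also a profile $\bar u^*$, within 1 of $-H(1-x^2/\ell^2)$, such that $\nu(\bar u=\bar u^*)\ge e^{-C\Theta}$.

(b) Condition on any profile $\bar u$. For every $x$, $k$, $y>0$ and every divisor $q$ of $N$,
$$\nu\big(u_{k+jq}(x)\le\bar u(x)-y\text{ for all }j\,\big|\,\bar u\big)\le\exp\Big(-\frac Nq\Big(\frac y4-C\log N\Big)\Big).$$
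The same bound holds with "$\ge\bar u(x)+y$".

(c) For an absolute constant $C_1$, $\ \nu(B_x>C_1N)\le e^{-cN/H^3}$.

*Proof.* Let $I$ be the set of integers $p$ with $|p|\le(N-1)/2$, and let $\omega_p=e^{2\pi ip/M}$. By Vandermonde's formula, $V(z)$ is a constant multiple of $\det(\omega_p^{z_k})$. Expanding the determinant gives
$$\sum_{S\subset\{1,\dots,N\},\ |S|=m}V(z\pm1_S)=e_mV(z), \tag{4.2}$$
where $e_m$ is the $m$th elementary symmetric function of the $\omega_p$. Inadmissible terms vanish, because two of their coordinates agree modulo $M$. By the $q$-binomial theorem,
$$e_0=1,\qquad \frac{e_m}{e_{m-1}}=\frac{\cos((m-1)\alpha)}{\sin(m\alpha)},\qquad\alpha=\frac{\pi}{2N}.$$

Let $m_x$ be the number of up-steps per period between fibres $x$ and $x+1$. Then $\bar u(x+1)-\bar u(x)=2(m_x-m_*)/N$. Repeated use of (4.2) shows that:

- the sequence $(m_x)$ has weight $\prod_xe_{m_x}$, subject to $\sum_x(m_x-m_*)=0$;
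- given this sequence, $z(x)$ has weight $V(z)^2$ among the fibres with the prescribed value of $\sum_{k=1}^Nz_k$.

Reduction modulo $M$ identifies the fibres of sum $\sigma$ with the $N$-subsets of $\mathbb Z_M$ of sum $\sigma$ modulo $M$. These $M$ classes have equal $V^2$-mass. To see this, sum $V(z)V(z+1_{\{k\}})$ over $k$ and over $z$ in one class, and apply (4.2) with each sign.

Consequently, the conditional law of a fibre is at most $M$ times the determinantal law (F5) associated with the characters $z\mapsto\omega_p^z$, $p\in I$. Here $\Pi(z,z)=1/2$. We write $\mathbb E$ for expectation under this determinantal law.

*(a)* By the mean value theorem, the second difference of $\log e_m$ is $-\alpha(\tan\theta_1+\cot\theta_2)$, with $\theta_1,\theta_2\in(0,\pi/2)$ within $\alpha$ of $m\alpha$. It is at most $-c/N$ everywhere and at least $-C/N$ on $[N/8,7N/8]$. Linear terms cancel in the product, so
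$$\exp\Big(-\frac CN\sum_x(m_x-m_*)^2\Big)\le\prod_x\frac{e_{m_x}}{e_{m_*}}\le\exp\Big(-\frac cN\sum_x(m_x-m_*)^2\Big),$$
where the lower bound requires all $m_x\in[N/8,7N/8]$. There are at most $(N+1)^{2\ell}=e^{o(N/\ell)}$ sequences.

If $\max|\bar u|\ge1$, then $\sum(m_x-m_*)^2\ge N^2/(8\ell)$. This proves the first claim. For the second, round $-H(1-x^2/\ell^2)$ to $(2/N)\mathbb Z$. The resulting sequence has $|m_x-m_*|\le NH/\ell+2$.

*(b)* We use a concentration bound of the type in [BD]. For $0\le\varphi\le1$ and $X=\sum_k\varphi(z_k)$,
$$\log\mathbb Ee^{X-\mathbb EX}\le2\operatorname{Var}X. \tag{4.3}$$
To prove it, note that tilting by $e^{tX}$ gives the determinantal law with projection $\Pi_t$ onto $e^{t\varphi/2}\operatorname{Ran}\Pi$. On $\operatorname{Ran}\Pi$, put $A=(\Pi e^{t\varphi}\Pi)^{-1/2}$. The map $U=e^{t\varphi/2}A$ is an isometry onto $\operatorname{Ran}\Pi_t$, and
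$$(1-\Pi_t)\varphi U=(1-\Pi_t)e^{t\varphi/2}(1-\Pi)\varphi\Pi A .$$
For $0\le t\le1$ we have $\|A\|\le1$, so the tilted variance is at most $e\operatorname{Var}X$. Integrating twice in $t$ gives (4.3).

By relabelling, assume $k=0$. Set
$$J=N/q,\qquad \bar z=\frac1N\sum_{k=1}^N(z_k-2k),\qquad y_0=\lfloor\bar z-y/2\rfloor+1 .$$
These are determined by $\bar u$. Let $\varphi(z)$ be the fractional part of $(z-y_0)/(2q)$, so that $\mathbb EX\le N/2$.

The nonconstant Fourier coefficients of $\varphi$ lie at the frequencies $Jr$, $1\le|r|\le q$, and have modulus at most $1/(4|r|)$. Hence
$$\operatorname{Var}X=\sum_{p\in I,\ p'\notin I}|\hat\varphi(p'-p)|^2\le CJ\log N .$$

On the event in (b), $z_{jq}<y_0+2qj$ for all $j$. Thus $\lfloor(z_k-y_0)/(2q)\rfloor\le j-1$ whenever $(j-1)q<k\le jq$. Summing over $k$ gives
$$\sum_{k=1}^Nz_k\le Ny_0+N(N-q)+2qX,$$
and therefore $\bar z\le y_0+2(X-\mathbb EX)/J$. So $X-\mathbb EX\ge J(y/4-1/2)$, and (4.3) proves the bound. The reflection $z_k\mapsto-z_{-k}$ gives the other direction.

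*(c)* Blocks are maximal occupied intervals of $\mathbb Z_M$. Put $\theta=\frac12(R+1)^{-3}$. For $n\le R+1$,
$$c_n:=e^{\theta n^4}-1\le\theta n^4e^{n/2}.$$
Expand $e^{\theta B_x}=\prod(1+c_n)$ over families of disjoint intervals. Any $n$ specified sites are occupied with probability at most $2^{-n}$, so
$$\mathbb Ee^{\theta B_x}\le\exp\Big(M\sum_{n\le R+1}c_n2^{-n}\Big)\le e^{C\theta N}.$$
Markov's inequality finishes the proof. ∎

## 5. Proof of Proposition 4

### Step 1. Fixing the boundary

Define the events
$$\mathcal A=\{h\le h^0,\ \ |u|\le R\text{ everywhere},\ \ |u|\le a\text{ on the end fibres}\},$$
$$\mathcal B=\{B_x>C_1N\text{ for some }x\}\cup\{u_{j\rho}(0)\le\bar u(0)-a\text{ for all }j\}.$$
By Lemma 5(b) with $q=N$, given any profile, we have $|u-\bar u|\le a$ everywhere with probability at least $1-e^{-cH}$. Lemma 5(a) and (4.1) then give
$$\nu(\mathcal A)\ge e^{-C\Theta},\qquad \nu(\max|u|>a+1)\le e^{-cH}. \tag{5.1}$$
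Lemma 5(b) with $q=\rho$, together with (c), gives $\nu(\mathcal B)\le e^{-c\sqrt H\Theta}$.

There is a pair $b$ of end fibres such that
$$\nu(\mathcal A\mid b)\ge\frac{\nu(\mathcal A)}3,\qquad\frac{\nu(\mathcal B\mid b)}{\nu(\mathcal A\mid b)}\le\frac{3\nu(\mathcal B)}{\nu(\mathcal A)}.$$
Indeed, the pairs violating a given one of these inequalities contribute at most a third of $\nu(\mathcal A)$.

Fix such a $b$. Let $\Omega$ be the distributive lattice of periodic stacks with end fibres $b$ and $|u|\le R$, and let $\pi$ be uniform on $\Omega$. Within $\Omega$ we have $\mathcal A=\{h\le h^0\}$, and
$$\pi(\mathcal A)\ge e^{-C\Theta},\qquad\pi(\mathcal B)\le e^{-c\sqrt H\Theta}. \tag{5.2}$$

Put $\Phi=N\bar u(0)$. The antisymmetry of the flat front gives
$$\pi(\Phi)\ge-2aN. \tag{5.3}$$
To see this, choose an integer $i\equiv\ell\pmod 2$ with $|i-s\ell|\le1$. Consider the periodic stacks with $h_k(\pm\ell)=2k\pm i$ and $|u|\le R$. The involution $h_k(x)\mapsto-h_{-k}(-x)$ preserves this set and changes the sign of $\Phi$, so $\Phi$ has mean zero on it. Lower this set by an even integer in $[a+1,2a]$ and apply (F2).

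### Step 2. Integration by parts

Fix $|x|<\ell$. Call $k$ *free* if $h_k(x-1)=h_k(x+1)=v$ and both values $h_k(x)=v\pm1$ respect $|u_k(x)|\le R$. A *run* is a maximal set of free indices with the same $v$. Runs are counted modulo $N$.

Given the other fibres, the heights at non-free indices are determined. A run of length $n$ has $n+1$ states: its last $j$ heights equal $v+1$ and the others equal $v-1$, where $0\le j\le n$.

Different runs do not constrain each other. Indeed, if paths $k$ and $k+1$ differ at $x-1$ or at $x+1$, then $h_k(x)\le h_{k+1}(x)$ holds automatically.

Write $\sum_\uparrow$ for a sum over the permitted upward moves $h\to h^\uparrow$ in $\Omega$. In such a sum, $n$ is the length of the run containing the move, and $f^\uparrow=f(h^\uparrow)$. Each run permits at most one upward move.

**Lemma 6.** If $f$ is a decreasing probability density with respect to $\pi$, then
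$$\pi(\Phi)-\pi(f\Phi)\le\ell\,\pi\Big(\sum_\uparrow n^2(f-f^\uparrow)\Big).$$

*Proof.* Let $U_x^+$ count the indices in one period for which
$$\min\{h_k(x-1),h_k(x+1)\}+1-2k-sx>R,$$
and let $U_x^-$ count those for which
$$\max\{h_k(x-1),h_k(x+1)\}-1-2k-sx<-R.$$
These are the local minima forced by the ceiling and the local maxima forced by the floor. The function $U_x^+$ is increasing and $U_x^-$ is decreasing.

Writing $\Delta$ for the second difference in $x$,
$$\frac12\sum_{k=1}^N\Delta h_k(x)=\sum_{\text{runs at }x}(n-2j)+U_x^+-U_x^- .$$
Multiply by $\psi(x)=\ell-|x|$ and sum by parts. Since $\bar u(\pm\ell)=0$, we get $-\Phi=Y+U$, where
$$Y=\sum_x\psi(x)\sum_{\text{runs at }x}(n-2j),\qquad U=\sum_x\psi(x)(U_x^+-U_x^-).$$

Put $w_j=(j+1)(n-j)\le n^2$. Then $n-2j=w_j-w_{j-1}$ and $w_{-1}=w_n=0$. Summation by parts within each run gives
$$\pi(fY)=\pi\Big(\sum_\uparrow\psi(x)w_j(f-f^\uparrow)\Big).$$
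Taking $f=1$ shows that $\pi(Y)=0$. Since $U$ is increasing, (F1) gives $\pi(fU)\le\pi(U)$. Hence $\pi(\Phi)-\pi(f\Phi)\le\pi(fY)$, which proves the lemma. ∎

### Step 3. The average height rises

Let $P_t$ be the semigroup of the stack dynamics restricted to $\Omega$. Set
$$g_t=P_t1_{\mathcal A},\qquad\lambda=H^{3/4}/\ell,\qquad G=e^{-\lambda\Phi},\qquad Z(t)=\pi(Gg_t^2).$$
Both $g_t$ and $G$ are decreasing. Therefore
$$-Z'(t)=\pi\Big(\sum_\uparrow(Gg_t-G^\uparrow g_t^\uparrow)(g_t-g_t^\uparrow)\Big)\ge Z(t)D(t),$$
where
$$D(t)=\frac1{Z(t)}\,\pi\Big(\sum_\uparrow G\,(g_t-g_t^\uparrow)^2\Big).$$

We have $\lambda|\Phi|\le\lambda RN\le\Theta$. By (5.2), $e^{-C\Theta}\le Z(t)\le e^\Theta$ for all $t$. So there is a time $t_*\le K\ell^2$ with
$$D(t_*)\le\frac{C\Theta}{K\ell^2},$$
where $C$ does not depend on $K$. Write $g=g_{t_*}$, $Z=Z(t_*)$ and $f=Gg^2/Z$. Then $f$ is a decreasing probability density, and $f\le e^{C\Theta}$.

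In $\Omega$ every block has length at most $R+1$, and each run at $x$ lies in a block at $x+1$. Hence $\sum_{\text{runs at }x}n^4\le B_{x+1}\le N^4$. Using (5.2),
$$\pi\Big(f\sum_{\text{runs at }x}n^4\Big)\le C_1N+N^4e^{C\Theta}\pi(\mathcal B)\le2C_1N. \tag{5.4}$$

For an upward move in the fibre at $x$,
$$f-f^\uparrow\le\frac{2Gg\,(g-g^\uparrow)}Z+2\lambda f\,1_{\{x=0\}} .$$
Lemma 6, Cauchy–Schwarz and (5.4) now give
$$\begin{aligned}\pi(\Phi)-\pi(f\Phi)&\le2\ell\sqrt{D(t_*)}\sqrt{4C_1\ell N}+4C_1\lambda\ell N\\&\le\frac{CHN}{\sqrt K}+4C_1H^{3/4}N .\end{aligned}$$
Fix $K$ so that this is at most $aN$ for large $\ell$. By (5.3), $\pi(f\Phi)\ge-3aN$. Jensen's inequality then gives
$$\frac{\pi(g^2)}{\pi(Gg^2)}=\pi(fe^{\lambda\Phi})\ge e^{-3\lambda aN}.$$

Let $\mu_t=g_t\pi/\pi(\mathcal A)$. By reversibility, this is the law at time $t$ of the chain started uniformly in $\mathcal A$. Since $\mathcal A$ is a sublattice of $\Omega$, (F1) and (F3) show that $\mu_t$ is associated. Thus
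$$\mu_{t_*}(G)\le\frac{\mu_{t_*}(Gg)}{\mu_{t_*}(g)}=\frac{\pi(Gg^2)}{\pi(g^2)}\le e^{3\lambda aN}.$$
Moreover, $\mu_t(G)$ is nonincreasing in $t$, because
$$\frac d{dt}\pi(Gg_t)=-\frac12\pi\Big(\sum_\uparrow(G-G^\uparrow)(g_t-g_t^\uparrow)\Big)\le0 .$$

For all $t\ge K\ell^2$, Markov's inequality gives $\mu_t(\bar u(0)\le-4a)\le e^{-\lambda aN}$. Also $\mu_t(\mathcal B)\le\pi(\mathcal B)/\pi(\mathcal A)\le e^{-\lambda aN}$. By the definition of $\mathcal B$,
$$\mu_t\big(u_{j\rho}(0)\le-5a\text{ for all }j\big)\le2e^{-\lambda aN}. \tag{5.5}$$

### Step 4. Every height rises

Let $X_t$ be the stack dynamics started from $h^0$, with the end fibres of $h^0$, and restricted to $|u|\le R$. Its law dominates $\mu_t$, so it also satisfies (5.5).

The law of $X_t$ is associated by (F3). It is also invariant under the shift $(h_k)\mapsto(h_{k+1}-2)$. The $N/\rho$ decreasing events in (5.5) are therefore equally likely and positively associated. For $t\ge K\ell^2$,
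$$\mathbb P\big(u_0(0)\le-5a\text{ in }X_t\big)\le\big(2e^{-\lambda aN}\big)^{\rho/N}\le\exp(-cH^{1/4}).$$
By (F4), with a smaller $c$, the same bound holds for the probability that this happens at some time in $[K\ell^2,\ell^4]$.

It remains to remove the restriction $|u|\le R$. By (5.1) and (F4), applied to each coordinate, the unrestricted process started from $\nu$ has $|u|\le a+1$ up to time $\ell^4$, with probability at least $1-e^{-cH}$.

Shift that process up and down by an even integer in $[H+2a,2H]$. On the event just described, the two shifted processes sandwich the unrestricted process started from $h^0$. The latter then has $|u|\le3H$ throughout, so it coincides with $X_t$.

Finally, (4.1) gives $u_0^0(0)\le2a-H+4$. The gain in height is thus at least $H-7a-4\ge H/2$. ∎

## 6. Proof of Theorem 2

Let $\ell$ be the smallest integer with $\ell^2/H\ge8L$. Then $\ell\le L$, and $\kappa=H/\ell^2$ lies in $[1/(9L),1/(8L)]$.

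Let $p(x)$ be the largest integer that has the parity of $x$ and is at most $\kappa x^2$. This path has steps $\pm1$ on $|x|\le2L$. Put
$$T=K\ell^2,\qquad c_n=-4L+2n\lfloor H/4\rfloor .$$
Let $E_n$ be the event that, throughout $[nT,\ell^4]$, every site of $Q$ with
$$y<2k+p(x)+c_n$$
is plus.

In $Q$ we have $|x|<L$ and $1\le y<2L$, so $E_0$ is vacuous. For some $n_*\le13L/H$ we have $c_{n_*}\ge2L$, and the inequality then holds on all of $Q$. Moreover,
$$n_*T\le117KL^2<\ell^4 .$$
So $E_{n_*}$ implies $\tau_L\le117KL^2$.

Fix $n<n_*$ and a site $(x_0,y_0,k_0)$ of $Q$ with $y_0<2k_0+p(x_0)+c_{n+1}$. At time $nT$, start a comparison process on $|x-x_0|\le\ell$ from the stack $2k+p(x)+c_n$. Freeze its end fibres and use the original ballots. All sites outside $Q$ are plus in the true process. Hence, on $E_n$, the true process dominates the comparison process up to time $\ell^4$.

Now keep the ballots with $|k-k_0|<N/2$ and repeat them under the translation $(N,N,N)$ of $\mathbb Z^3$. This produces the periodic stack dynamics. The spin at our site is unaffected up to time $\ell^4$ unless its genealogy contains a chain of $q=\lfloor N/2\rfloor$ successive rings. That has probability at most $(6\ell^4)^q/q!\le e^{-N}$.

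After a translation, Proposition 4 applies with $s=2\kappa x_0$. Since $c_{n+1}-c_n\le H/2$, our site is plus in the periodic process throughout $[(n+1)T,\ell^4]$, except with probability $\exp(-cH^{1/4})$. Therefore
$$\mathbb P(E_n\setminus E_{n+1})\le L^3\big(\exp(-cH^{1/4})+e^{-N}\big).$$
Summing over $n<n_*$ proves the theorem. ∎

## 7. Proof of Theorem 3

As in [BM], we use an observable that measures the size of the minus phase and ignores thermal fluctuations. We bound its rate of change by the entropy production.

In this section $\pi(\sigma)\propto e^{-2\beta|\partial\sigma|}$ is the Gibbs measure, where $\partial\sigma$ is the set of closed unit plaquettes separating unequal spins. Write $\sigma^x$ for $\sigma$ flipped at $x$. The heat-bath conductances are
$$\kappa(\sigma,x)=\frac{\pi(\sigma)\pi(\sigma^x)}{\pi(\sigma)+\pi(\sigma^x)} .$$

**Contours.** A contour $\gamma$ is a connected component of $\partial\sigma$. It is the boundary of a unique finite set $I(\gamma)\subset Q$, and $|I(\gamma)|\le|\gamma|^2$. Flipping $I(\gamma)$ erases $\gamma$ and leaves the other contours unchanged.

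We use the standard Peierls bounds. At most $C^n$ contours of size $n$ contain a given plaquette or enclose a given site. Distinct prescribed contours all occur with probability at most $\prod e^{-2\beta|\gamma|}$.

Put $k=\varepsilon\log L$ and $k'=k/2^{d+1}$. The constant $\varepsilon=\varepsilon(d)$ is fixed below, independently of $\beta$. Take $\beta_0$ large enough that
$$\sum_{|\gamma|>k'}|\gamma|^5e^{-\beta|\gamma|}\le\frac1L,\qquad\sum_{\gamma\ni P}|\gamma|^5e^{-2\beta|\gamma|}\le1 \tag{7.1}$$
for every plaquette $P$.

Let $F(\sigma)$ be the number of minus spins left after all contours of size at most $k$ are erased. Let $S(\sigma)$ be the total size of the contours larger than $k'$.

**Initial law and entropy.** Start from $\pi$ conditioned on the outermost layer of $Q$ being minus. This event has probability at least $e^{-C\beta L^{d-1}}$. Let $f_t$ be the density at time $t$ with respect to $\pi$. By (7.1), applied both in $Q$ and in the inner cube,
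$$\pi(F>0)\le1/L,\qquad\pi(f_0F)\ge(1-1/L)L^d. \tag{7.2}$$

Define
$$D_x(f)=\sum_\sigma\kappa(\sigma,x)\Big(\sqrt{f(\sigma)}-\sqrt{f(\sigma^x)}\Big)^2,\qquad D=\sum_xD_x .$$
The entropy $\pi(f_t\log f_t)$ starts below $C\beta L^{d-1}$ and decreases at rate at least $2D(f_t)$. The Peierls bound and (7.1) also give $\pi(e^{\beta S})\le e$. With the entropy inequality, these imply
$$\int_0^\infty D(f_t)\,dt\le C\beta L^{d-1},\qquad\pi(f_tS)\le CL^{d-1}. \tag{7.3}$$

Write $f=f_t$ and $D=D(f_t)$. By Cauchy–Schwarz,
$$\Big|\frac d{dt}\pi(fF)\Big|\le\sqrt{D\,\Gamma},\qquad\Gamma=\sum_{\sigma,x}\kappa(\sigma,x)f(\sigma)\big(F(\sigma)-F(\sigma^x)\big)^2. \tag{7.4}$$
We claim that
$$\Gamma\le CL^{d-1}+LD. \tag{7.5}$$

**The effect of one flip.** Say that a contour *touches* $x$ if it meets the closed unit cube centred at $x$. At most $2^d$ contours do so. A flip at $x$ changes only these contours, and it changes their total size by at most $2d$.

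Thus $F(\sigma)\ne F(\sigma^x)$ forces a contour larger than $k'$ to touch $x$ in both configurations. After erasure, the two configurations differ only at $x$ and inside the erased contours that touch $x$. Define
$$W(\sigma,x)=1\{\text{a contour larger than }k'\text{ touches }x\}\Big(1+\sum_{\gamma\text{ touches }x,\ |\gamma|\le k}|\gamma|^4\Big).$$
Then $(F(\sigma)-F(\sigma^x))^2\le C(W(\sigma,x)+W(\sigma^x,x))$.

Use the symmetry of $\kappa$, the bound $\kappa(\sigma,x)\le\pi(\sigma)$, and
$$f(\sigma^x)\le2f(\sigma)+2\Big(\sqrt{f(\sigma)}-\sqrt{f(\sigma^x)}\Big)^2 .$$
These give
$$\Gamma\le Ck^4D+C\pi(fS)+C\sum_{|\gamma|\le k}|\gamma|^5\,\pi(f1_{A_\gamma}). \tag{7.6}$$
Here $A_\gamma$ is the event that $\gamma$ occurs and that either $|\gamma|>k'$, or another contour larger than $k'$ lies within distance $\sqrt d$ of $\gamma$.

**A Peierls bound out of equilibrium.** For $\sigma\in A_\gamma$, let $\sigma'$ be $\sigma$ with $\gamma$ erased. Then
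$$\pi(\sigma)f(\sigma)\le2e^{-2\beta|\gamma|}\pi(\sigma')f(\sigma')+2\pi(\sigma)\Big(\sqrt{f(\sigma)}-\sqrt{f(\sigma')}\Big)^2. \tag{7.7}$$
Erasure is injective and preserves the other contours. By (7.1), the first term contributes at most $C+C\pi(fS)$ to the sum in (7.6).

For the second term, flip the sites of $I(\gamma)$ in lexicographic order. On every coordinate line, the part not yet flipped is the intersection of $I(\gamma)$ with a half-line. Its boundary therefore has size at most $|\gamma|$. So every intermediate configuration has weight at least $\pi(\sigma)$, and every conductance along the path is at least $\pi(\sigma)/2$.

For fixed $\gamma$ and a fixed step, the intermediate configuration determines $\sigma$. By Cauchy–Schwarz, the second term of (7.7), summed over $\sigma$, is at most
$$4|\gamma|^2\sum_{x\in I(\gamma)}D_x .$$
Its contribution to (7.6) is at most $C^kD$. Choose $\varepsilon$ so that $C^k\le\sqrt L$. Together with (7.3), this proves (7.5).

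**Conclusion.** Integrating (7.4) and using (7.3) and (7.5),
$$|\pi(f_tF)-\pi(f_0F)|\le C\sqrt{\beta t}\,L^{d-1}+C\beta L^{d-1/2}.$$
For $t=cL^2/\beta$, with $c$ small and $L$ large, this is at most $L^d/10$. Since $F\le L^d$, (7.2) shows that $F>0$ with probability at least $4/5$ at time $t$. In equilibrium this probability is at most $1/L$. Hence $T_{\rm mix}\ge cL^2/\beta$. ∎

## References

[AT] A. Aggarwal, F. Toninelli, *Mixing times for Glauber dynamics of lozenge tilings of the hexagon*, arXiv:2605.26664.

[BD] J. Breuer, M. Duits, *The Nevai condition and a local law of large numbers for orthogonal polynomial ensembles*, Adv. Math. 265 (2014).

[BM] T. Bodineau, F. Martinelli, *Some new results on the kinetic Ising model in a pure phase*, J. Stat. Phys. 109 (2002).

[CMST] P. Caputo, F. Martinelli, F. Simenhaus, F. L. Toninelli, *"Zero" temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion*, Comm. Pure Appl. Math. 64 (2011); arXiv:1007.3599.

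[D] E. B. Davies, *Large deviations for heat kernels on graphs*, J. London Math. Soc. 47 (1993).

[EFP] A. Etheridge, N. Freeman, S. Penington, *Branching Brownian motion, mean curvature flow and the motion of hybrid zones*, Electron. J. Probab. 22 (2017).

[FKG] C. M. Fortuin, P. W. Kasteleyn, J. Ginibre, *Correlation inequalities on some partially ordered sets*, Comm. Math. Phys. 22 (1971).

[FSS] L. R. Fontes, R. H. Schonmann, V. Sidoravicius, *Stretched exponential fixation in stochastic Ising models at zero temperature*, Comm. Math. Phys. 228 (2002).

[GG] S. Ganguly, R. Gheissari, *Polynomial mixing for 2D Ising with plus boundary conditions*, arXiv:2611.31180.

[Ha] T. E. Harris, *A correlation inequality for Markov processes in partially ordered state spaces*, Ann. Probab. 5 (1977).

[HD] X. Huang, R. Durrett, *Motion by mean curvature in interacting particle systems*, arXiv preprint (2020).

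[Ho] R. Holley, *Remarks on the FKG inequalities*, Comm. Math. Phys. 36 (1974).

[La] H. Lacoin, *Approximate Lifshitz law for the zero-temperature stochastic Ising model in any dimension*, Comm. Math. Phys. 318 (2013); arXiv:1102.3466.

[Li] I. M. Lifshitz, *Kinetics of ordering during second-order phase transitions*, Sov. Phys. JETP 15 (1962).

[LRS] M. Luby, D. Randall, A. Sinclair, *Markov chain algorithms for planar lattice structures*, SIAM J. Comput. 31 (2001).

[LST] H. Lacoin, F. Simenhaus, F. L. Toninelli, *Zero-temperature 2D stochastic Ising model and anisotropic curve-shortening flow*, J. Eur. Math. Soc. 16 (2014).

[Ly] R. Lyons, *Determinantal probability measures*, Publ. Math. IHÉS 98 (2003).

[W] D. B. Wilson, *Mixing times of lozenge tiling and card shuffling Markov chains*, Ann. Appl. Probab. 14 (2004).
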